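\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\Fvol}{Fvol}
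\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[$F$-volume and normalized volume]{The Normalized Volume of a Singularity\\ is the Limit of its $F$-Volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalized volume of a complex klt singularity is the limit of the $F$-volumes of its reductions to prime characteristic. This answers a question of Li, Liu and Xu, and the formula extends to all normal singularities. It follows that, in large characteristic, the $F$-signature agrees with the normalized volume up to factors depending only on the dimension. It also follows that Frobenius splittings detect K-semistability of Fano varieties, and that a klt singularity has the Uniform Symbolic Topology Property with a constant depending only on its dimension and volume.

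We also compare $F$-pure and log canonical thresholds uniformly in the ideal. For every $\epsilon>0$, in a general reduction of a $d$-dimensional klt singularity, all nonzero proper ideals satisfy $\fpt(\fa)\geq(1-\epsilon)\lct(\fa)/d$. The factor $d$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

All rings in this article are commutative and Noetherian. A \emph{complex singularity} is the local ring $(R,\fm)$ of a closed point on a normal complex variety of dimension $d\geq1$. Reducing its equations modulo primes gives local rings $R_\mu$ of prime characteristic. Our conventions are in Section~\ref{sec:reduction}. When everything is defined over $\QQ$, ``for general $\mu$'' means ``for $p\gg0$'' and $\lim_\mu$ means $\lim_{p\to\infty}$.

The basic link between the geometry of $R$ and the Frobenius maps of the rings $R_\mu$ compares the log canonical threshold with the $F$-pure threshold.

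\begin{theorem}[Reduction of One Ideal]\label{thm:one}
Let $(R,\Delta)$ be a complex klt singularity, $0\neq\fa\subseteq\fm$ an ideal, and $\epsilon>0$. For general $\mu$ the pair $(R_\mu,\Delta_\mu)$ is strongly $F$-regular and
\[
(1-\epsilon)\lct(\fa)\leq\fpt(\fa_\mu)\leq\lct(\fa_\mu)=\lct(\fa).
\]
The sources are as follows.
\begin{itemize}
\item $F$-pure pairs are log canonical, which gives the upper bound, \cite{HW,TW}.
\item Klt pairs reduce to strongly $F$-regular pairs, which gives the lower bound, \cite{HY} and \cite[Corollary~3.4]{Takagi}.
\item For the formulation in terms of thresholds, see \cite{MTW}.
\end{itemize}
\end{theorem}

In Theorem~\ref{thm:one} the ideal is chosen before the prime. The theorem therefore gives no control of statements about \emph{all} ideals of $R_\mu$, since the complexity of an ideal may be far larger than $p$.

This difficulty appears in Polstra's work \cite{Polstra}. He proved that an $F$-finite strongly $F$-regular domain has the \emph{Uniform Symbolic Topology Property}: one constant $C$ gives $I^{(Cn)}\subseteq I^n$ for all ideals $I$ and all $n$. He pointed out that his constants depend on the characteristic, so that the theorem does not pass to klt singularities. He also noted that numerical invariants defined by Frobenius present the same problem.

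The central such invariant is the $F$-signature $s(R_\mu)$. Carvajal-Rojas, Schwede and Tucker asked whether it stays away from zero when $R$ is klt, \cite[Question~5.9]{CST}. After partial results in \cite{TY,LiuPande}, this was recently proved by Ajit and Apsley \cite{AA} and, independently, by Luo and Polstra \cite{LuoPolstra}. Luo and Polstra deduced the Uniform Symbolic Topology Property for klt singularities. These theorems show that Frobenius invariants do not collapse as $p$ grows, but they do not identify a limit.

A candidate for a limit comes from K-stability. Li's \emph{normalized volume} \cite{Li18} is the invariant on which the local theory of K-stability is built. By a theorem of Liu, \cite[Theorem~27]{Liu} and \cite[Section~2]{LLX}, it is given by the first formula below. The second formula defines the \emph{$F$-volume} of a strongly $F$-regular pair, see \cite[Section~6]{LLX}:
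\[
\nvol(R,\Delta)=\inf_{\fa}\ \lct(\fa)^d\mult(\fa),
\qquad
\Fvol(R_\mu,\Delta_\mu)=\inf_{\fa}\ \fpt(\fa)^d\mult(\fa).
\]
Each infimum runs over all ideals primary to the maximal ideal, and $\mult$ is the Hilbert--Samuel multiplicity. We set $\Fvol=0$ for pairs that are not strongly $F$-regular.

\begin{question}[{Li--Liu--Xu, \cite[Section~6]{LLX}}]\label{q:LLX}
Is the normalized volume of a complex klt singularity the limit of the $F$-volumes of its reductions?
\end{question}

\subsection*{Summary of Main Results}
We answer Question~\ref{q:LLX} in all dimensions. For a complex singularity $R$, not necessarily $\QQ$-Gorenstein, put
\[
\nvol(R):=\sup\{\nvol(R,\Delta)\mid (R,\Delta)\text{ is klt}\}.
\]
We set $\nvol(R)=0$ if there is no such $\Delta$, that is, if $R$ is not of klt type. If $R$ is klt, then $\nvol(R)$ is its usual normalized volume.

\begin{maintheorem}\label{main:volume}
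Let $R$ be a complex singularity.
\begin{enumerate}
\item If $(R,\Delta)$ is klt, then $\lim_\mu\Fvol(R_\mu,\Delta_\mu)=\nvol(R,\Delta)$.
\item With no further hypothesis on $R$, $\lim_\mu\Fvol(R_\mu)=\nvol(R)$.
\end{enumerate}
\end{maintheorem}

Liu compared the $F$-volume with the $F$-signature in a fixed characteristic, see \cite[Section~6]{LLX} and Proposition~\ref{prop:signature}. Main Theorem~\ref{main:volume} turns this into a comparison across characteristics.

\begin{maintheorem}\label{main:signature}
Let $(R,\Delta)$ be a complex klt singularity of dimension $d$. Then
\[
\frac{\nvol(R,\Delta)}{d!\,d^d}\leq\liminf_\mu s(R_\mu,\Delta_\mu)\leq\limsup_\mu s(R_\mu,\Delta_\mu)\leq\frac{\nvol(R,\Delta)}{d!\,2^{d-1}}.
\]
For an arbitrary complex singularity $R$, the lower and upper limits of $s(R_\mu)$ lie between $\nvol(R)/(d!\,d^d)$ and $\nvol(R)/d!$.
\end{maintheorem}

\begin{remark}
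The closest earlier lower bound is \cite[Main Theorem~3]{LuoPolstra}. It applies to standard graded rings and has the form $C\cdot\nvol(R,\Delta)^d$, with $C$ depending on the embedding dimension. Main Theorem~\ref{main:signature} needs no grading, is linear in the volume, and has a constant depending only on $d$. It contains the positivity theorem of \cite{AA,LuoPolstra}, and also the converse from \cite{AA}: uniform positivity of the $F$-signature forces klt type.
\end{remark}

The method also reverses the quantifiers in Theorem~\ref{thm:one}, at the cost of a factor $d$.

\begin{maintheorem}\label{main:thresholds}
Let $(R,\Delta)$ be a complex klt singularity of dimension $d$ and let $\epsilon>0$. For general $\mu$, every nonzero proper ideal $\fa\subseteq R_\mu$ satisfies
\[
\frac{1-\epsilon}{d}\,\lct(\fa)\leq\fpt(\fa)\leq\lct(\fa).
\]
\end{maintheorem}

\begin{remark}
The factor $d$ in Main Theorem~\ref{main:thresholds} and the upper bound for klt pairs in Main Theorem~\ref{main:signature} are optimal, see Remark~\ref{rem:sharp}. We do not prove that the $F$-signatures themselves converge, nor that the constant $d!\,d^d$ is optimal.
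\end{remark}

The proof of Main Theorem~\ref{main:volume} uses the automorphisms of the completion of $R_\mu$ that are the identity modulo a fixed element $\delta$. A convexity argument shows that the $F$-volume can be computed with ideals invariant under these automorphisms. An invariant ideal is nearly a $p^e$th Frobenius power for every $e$, with an error controlled by $\delta$ alone. Taking a Frobenius root then replaces it by an ideal containing a power of $\fm$ that does not depend on $p$. Such ideals form a bounded family, and Theorem~\ref{thm:one} applies to them uniformly.

Two ingredients come from earlier work. The averaging of two filtrations is the construction of Xu and Zhuang \cite{XZ}, see also \cite{BLQ}. Clearing the denominators of a Taylor expansion with a Jacobian determinant is the device of \cite[Lemma~3.1]{LuoPolstra}, and a related device is used in \cite{AA}.

\subsection*{Paper Organization}
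Section~\ref{sec:prelim} reviews splitting ideals, thresholds and reduction, and treats bounded families of ideals. Section~\ref{sec:invariant} takes place in a fixed characteristic and contains the results on invariant ideals. Section~\ref{sec:main} proves the main theorems. Section~\ref{sec:applications} gives applications to symbolic powers and to Fano varieties.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Splitting Ideals and $F$-pure Thresholds}

\begin{setting}\label{set:p}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $(R,\fm)$ be the local ring of a closed point on a normal $k$-variety of dimension $d\geq1$, and let $\Delta$ be an effective $\QQ$-divisor on $\Spec(R)$. We write $q=p^e$ and $q'=p^{e'}$, and $\ell$ denotes length.
\end{setting}

The \emph{$e$th splitting ideal} of the pair is
\[
I_e=\{r\in R\mid \varphi(F^e_*r)\in\fm\text{ for all }\varphi\in\Hom_R(F^e_*R(\lceil q\Delta\rceil),R)\}.
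\]
It contains $\fm^{[q]}$, and its formation commutes with completion. The pair is \emph{strongly $F$-regular} if $\bigcap_eI_e=0$. The \emph{$F$-signature} is $s(R,\Delta)=\lim_e\ell(R/I_e)/q^d$. This limit exists, and it is positive exactly for strongly $F$-regular pairs, \cite{AL,Tucker,BST}.

For a strongly $F$-regular pair, an ideal $0\neq\fa\subseteq\fm$, and $e$ large enough that $I_e\neq R$, put
\[
\nu_e(\fa)=\max\{n\mid\fa^n\not\subseteq I_e\},\qquad \fpt(\fa)=\lim_{e\to\infty}\nu_e(\fa)/q.
\]
The divisor $\Delta$ is suppressed from the notation for thresholds. The more common rounding $\lceil(q-1)\Delta\rceil$ differs from ours by a bounded divisor and gives the same notions, cf.\ \cite[Section~4]{BST}. The following facts are well known.

\begin{lemma}\label{lem:basic}
Let $(R,\Delta)$ be strongly $F$-regular, and let $\fa,\fb$ be nonzero proper ideals.
\begin{enumerate}
\item\label{b:sup} The sequence $\nu_e(\fa)/q$ is nondecreasing. Hence $\fpt(\fa)>0$, and $\fa^n\subseteq I_e$ whenever $n>q\fpt(\fa)$.
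\item\label{b:rules} The threshold increases with the ideal and depends only on its integral closure. Moreover, $\fpt(\fa^n)=\fpt(\fa)/n$ and $\fpt(\fa+\fb)\leq\fpt(\fa)+\fpt(\fb)$.
\item\label{b:skoda} If $J$ is $\fm$-primary and $J^{[q']}\subseteq I_{e+e'}$ for all $e'$, then $\fpt(J)\leq d/q$. In particular, $\fpt(\fm)\leq d$.
\item\label{b:frob} If $\delta\in R$ vanishes on $\Supp(\Delta)$, then $(\delta I_e)^{[q']}\subseteq I_{e+e'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=\lceil q\Delta\rceil$. Since $R$ is $F$-pure, $R(D)\to F_*R(pD)$ splits. As $pD\geq\lceil pq\Delta\rceil$, composing with a splitting shows that $r\notin I_e$ implies $r^p\notin I_{e+1}$. This proves (\ref{b:sup}).

For (\ref{b:rules}), we have $\nu_e(\fa^n)=\lfloor\nu_e(\fa)/n\rfloor$ and $\nu_e(\fa+\fb)\leq\nu_e(\fa)+\nu_e(\fb)$. If $\fa$ is a reduction of $\fb$, then $\fb^{n+r}\subseteq\fa^n$ for some $r$ and all $n$, so $\nu_e(\fb)\leq\nu_e(\fa)+r$.

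For (\ref{b:skoda}), take a reduction $J'$ of $J$ with $d$ generators. Then $(J')^{dq'}\subseteq J^{[q']}\subseteq I_{e+e'}$.

For (\ref{b:frob}), let $\varphi\in\Hom_R(F^{e+e'}_*R(\lceil qq'\Delta\rceil),R)$. Since $\delta R(D)\subseteq R(\lfloor q\Delta\rfloor)$, the rule $F^e_*u\mapsto\varphi(F^{e+e'}_*(\delta u)^{q'})$ defines an $R$-linear map $F^e_*R(D)\to R$. This map sends $F^e_*I_e$ into $\fm$.
\end{proof}

\subsection{Log Canonical Thresholds}
Let $(R,\Delta)$ be a klt pair in any characteristic. For a prime divisor $E$ over $\Spec(R)$, write $A_\Delta(E)>0$ for its log discrepancy. Then
\[
\frac1{\lct(\fa)}=\sup_E\frac{\ord_E(\fa)}{A_\Delta(E)}.
\]
Consequently, for nonzero proper ideals,
\begin{equation}\label{eq:lct}
\fa^i\fb^j\subseteq\fc^l\quad\Longrightarrow\quad\frac l{\lct(\fc)}\leq\frac i{\lct(\fa)}+\frac j{\lct(\fb)}.
\end{equation}
A strongly $F$-regular pair with $K_R+\Delta$ $\QQ$-Cartier is klt, and $\fpt(\fa)\leq\lct(\fa)$ for all of its nonzero proper ideals, \cite[Theorem~3.3]{HW} and \cite{TW}.

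\subsection{Reduction to Prime Characteristic}\label{sec:reduction}
Let $R$ be a complex singularity. A \emph{model} consists of a finitely generated subring $B\subseteq\CC$, a finitely generated $B$-algebra $A_B$, and an ideal $\fm_B$ with $A_B/\fm_B=B$, such that $R$ is the localization of $A_B\otimes_B\CC$ at the extension of $\fm_B$. After enlarging $B$, any finite collection of elements, ideals, divisors and birational models is defined over $B$.

A \emph{reduction} is a homomorphism $\mu:B\to\overline{\mathbb F}_p$ for some prime $p$. Base change along $\mu$ and localization produce $R_\mu$, $\Delta_\mu$, $\fa_\mu$, and so on. A statement holds \emph{for general $\mu$} if there is $0\neq b\in B$ such that it holds whenever $\mu(b)\neq0$. Limits over $\mu$ are taken in this sense. For instance,
\[
\limsup_\mu f(\mu)=\inf_{b\neq0}\ \sup_{\mu(b)\neq0}f(\mu).
\]
Suppose $B\subseteq B'$ are finitely generated subrings of $\CC$ and $0\neq b'\in B'$. A general reduction of $B$ extends to a reduction of $B'$ that does not kill $b'$, \cite[Proposition~5.23]{AM}. So enlarging $B$ does not affect these notions.

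For general $\mu$, the ring $R_\mu$ is as in Setting~\ref{set:p} and has dimension $d$. By standard spreading out, any finite list of the following is preserved by general reduction:
\begin{itemize}
\item the multiplicity of an $\fm$-primary ideal or of a quotient $R/fR$, by generic freeness of the associated graded ring;
\item a divisorial ideal, in the sense that $R(-D)_\mu=R_\mu(-D_\mu)$;
\item the order of an ideal, or of a rational top form, along a prime divisor on a resolution.
\end{itemize}

Theorem~\ref{thm:one} is automatically uniform on bounded families of ideals.

\begin{lemma}\label{lem:bounded}
Let $(R,\Delta)$ be a complex klt singularity, $N\geq1$, and $0<\epsilon<1$. For general $\mu$, every ideal $\fc$ with $\fm_\mu^N\subseteq\fc\subseteq\fm_\mu$ satisfies
\begin{equation}\label{eq:bounded}
\fpt(\fc)\geq(1-\epsilon)\lct(\fc)\quad\text{and}\quad\fpt(\fc)^d\mult(\fc)\geq(1-\epsilon)^d\,\nvol(R,\Delta).
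\end{equation}
\end{lemma}

\begin{proof}
Choose $g_1,\dots,g_r\in\fm_B$ generating the $B$-module $\fm_B/\fm_B^N$. Over the scheme $H=\Spec B[u_{ij}\mid1\leq i,j\leq r]$ consider the family of ideals
\[
\fm_B^N+\Big(\sum_ju_{ij}g_j\ \Big|\ 1\leq i\leq r\Big).
\]
Each ideal $\fc$ in the statement is the member of this family at an $\overline{\mathbb F}_p$-point of $H$ lying over $\mu$. Call a closed set $Z\subseteq H$ \emph{good} if there is $0\neq b\in B$ such that \eqref{eq:bounded} holds, for all $p$, at all $\overline{\mathbb F}_p$-points of $Z$ where $b\neq0$. We must show that $H$ is good.

If it is not, choose a minimal closed set $Z$ that is not good. Finite unions of good sets are good, so $Z=\Spec(B_1)$ for a domain $B_1$. The map $B\to B_1$ is injective, since a nonzero element of its kernel would show that $Z$ is good. We can therefore embed $B_1$ in $\CC$ over $B$.

The family now defines a single $\fm$-primary ideal of $R$ with a model over $B_1$. Apply Theorem~\ref{thm:one} and Liu's formula for $\nvol$ to this ideal. We obtain $0\neq b_1\in B_1$ such that \eqref{eq:bounded} holds at the points of $Z$ where $b_1\neq0$. The set $Z\cap V(b_1)$ is good by minimality. Hence $Z$ is good, a contradiction.
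\end{proof}

\section{On Invariant Ideals, Frobenius Roots, and the $F$-volume}\label{sec:invariant}

In this section $(R,\Delta)$ is as in Setting~\ref{set:p}.

\subsection{Invariant Ideals}
Write $R$ as a localization of a domain $k[x_1,\dots,x_d,z_1,\dots,z_c]/P$. By generic smoothness, the variables can be ordered and $f_1,\dots,f_c\in P$ can be chosen so that $g=\det(\partial f_i/\partial z_j)$ is nonzero in $R$.

\begin{definition}\label{def:multiplier}
A \emph{Taylor multiplier} of $(R,\Delta)$ is a nonzero element $\delta\in g^2R\cap\fm^2$, for some such $g$, that vanishes on $\Supp(\Delta)$. We always write
\[
\gamma=\delta^{2d}.
\]
\end{definition}

The definition also makes sense over $\CC$. A Taylor multiplier of a complex pair reduces to a Taylor multiplier of $(R_\mu,\Delta_\mu)$ for general $\mu$. This is the source of uniformity in $p$.

Fix a Taylor multiplier $\delta$. Let $G$ be the group of $k$-algebra automorphisms $\sigma$ of $\widehat R$ such that $\sigma(r)\equiv r\bmod\delta\widehat R$ for all $r\in\widehat R$. An ideal $J\subseteq R$ is \emph{invariant} if $\sigma(J\widehat R)=J\widehat R$ for all $\sigma\in G$.

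The group $G$ fixes every ideal of $\widehat R$ containing $\delta$. So it fixes each prime divisor contained in $V(\delta)$, and in particular it preserves the pullback of $\Delta$. The following ideals are therefore invariant:
\begin{itemize}
\item ideals containing $\delta$;
\item the ideals $R(-D)$, for $D$ an effective Weil divisor supported on $V(\delta)$;
\item the splitting ideals $I_e$;
\item sums, products and Frobenius powers of invariant ideals.
\end{itemize}

Let $\mathbb K$ be the fraction field of $R$. Since $g\neq0$, the extension $k(x_1,\dots,x_d)\subseteq\mathbb K$ is finite and separable. Hence there is a unique $k$-algebra homomorphism
\[
\tau:\mathbb K\to\mathbb K[[y_1,\dots,y_d]],\qquad\tau(r)=\sum_{\alpha\in\NN^d}\partial_\alpha(r)y^\alpha,
\]
with $\partial_0(r)=r$ and $\tau(x_i)=x_i+y_i$. The first paragraph of the next proof is the computation of \cite[Lemma~3.1]{LuoPolstra}.

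\begin{lemma}\label{lem:taylor}
If $J$ is invariant, then $\delta^{2|\alpha|}\partial_\alpha(J)\subseteq J$ for all $\alpha\in\NN^d$.
\end{lemma}

\begin{proof}
For $h\in R$, let $\tau_h$ be $\tau$ followed by the substitution $y\mapsto hy$. Let $f$ be the column vector $(f_i)$, with Jacobian matrices $f_x,f_z$ evaluated in $R$, and let $u=(u_1,\dots,u_c)$ be variables. Expanding gives
\[
f\big(x+g^2y,\ z+g\adj(f_z)u\big)=g^2\big(u+f_xy+Q(y,u)\big),
\]
where $Q$ has entries in $(y,u)^2R[y,u]$. By iteration, $u+f_xy+Q(y,u)=0$ has a solution $u(y)$ with entries in $(y)R[[y]]$. Both $z+g\adj(f_z)u(y)$ and $\tau_{g^2}(z)$ solve the equation $f(x+g^2y,Z)=0$ with $Z\equiv z\bmod(y)$. They agree by uniqueness in Hensel's lemma over $\mathbb K[[y]]$. Thus $\tau_{g^2}(R)\subseteq R[[y]]$, and so $\tau_\delta(R)\subseteq R[[y]]$.

For $\xi\in k^d$, substitute $y=\delta\xi$ in $\tau_\delta$. We obtain a $k$-algebra homomorphism
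\[
\sigma_\xi:R\to\widehat R,\qquad\sigma_\xi(r)=\sum_\alpha\xi^\alpha\delta^{2|\alpha|}\partial_\alpha(r),
\]
whose $\alpha$th term lies in $\delta^{|\alpha|}R$. It is local, so it extends to an endomorphism of $\widehat R$ that is the identity modulo $\delta$. Because $\delta\in\fm^2$, this endomorphism is surjective, hence bijective. So $\sigma_\xi\in G$.

Let $r\in J$ and $N\geq1$. Modulo $J+\fm^N$, the expression $\sigma_\xi(r)$ is a polynomial in $\xi$ that vanishes on $k^d$. Its coefficients vanish because $k$ is infinite. Krull's intersection theorem finishes the proof.
\end{proof}

\subsection{Frobenius Roots}
The first containment in the next theorem is of the kind supplied by the uniform multipliers of \cite[Section~2]{Polstra}. Invariance supplies the second.

\begin{theorem}\label{thm:root}
Let $J$ be an invariant ideal. For every $q=p^e$ there is an ideal $\fc\subseteq R$ with
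\[
\gamma^qJ\subseteq\fc^{[q]}\subseteq J.
\]
\end{theorem}

\begin{proof}
Let $\Lambda=\{0,\dots,q-1\}^d$. The monomials $x^\beta$ with $\beta\in\Lambda$ form a basis of $\mathbb K$ over $\mathbb K^q$. For $r\in J$ write $r=\sum_{\beta\in\Lambda}r_\beta^qx^\beta$ with $r_\beta\in\mathbb K$. Since $\tau(r_\beta^q)\equiv r_\beta^q$ modulo $(y_1^q,\dots,y_d^q)$, we have an identity of polynomials
\[
\sum_{\alpha\in\Lambda}\partial_\alpha(r)y^\alpha=\sum_{\beta\in\Lambda}r_\beta^q(x+y)^\beta.
\]
Replace $y$ by $y-x$ and compare coefficients:
\[
r_\beta^q=\sum_{\alpha\in\Lambda,\ \alpha\geq\beta}\binom\alpha\beta(-x)^{\alpha-\beta}\partial_\alpha(r).
\]
We have $2|\alpha|\leq2dq$ for $\alpha\in\Lambda$, so Lemma~\ref{lem:taylor} gives $(\gamma r_\beta)^q\in J$. As $R$ is normal, $\gamma r_\beta\in R$.

Let $\fc$ be generated by the elements $\gamma r_\beta$ for $r\in J$ and $\beta\in\Lambda$. Then $\fc^{[q]}\subseteq J$, and
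\begin{equation}\label{eq:expand}
\gamma^qr=\sum_{\beta\in\Lambda}(\gamma r_\beta)^qx^\beta
\end{equation}
lies in $\fc^{[q]}$ for every $r\in J$.
\end{proof}

The case $J=R$ yields an asymptotic form of Lech's inequality, cf.\ \cite{HMQS,BlumLiu}.

\begin{lemma}\label{lem:lech}
There is a constant $C_R$ such that every ideal $J$ with $\fm^N\subseteq J\subseteq\fm$ satisfies
\[
\mult(J)\leq d!\,\ell(R/J)+C_RN^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $M_e$ be the quotient of $F^e_*R$ by the submodule generated by the $q^d$ elements $F^e_*x^\beta$ with $\beta\in\Lambda$. By \eqref{eq:expand} for the unit ideal, $\gamma M_e=0$. Also $M_e$ is generated by $\ell(R/\fm^{[q]})\leq C_1q^d$ elements, for some constant $C_1$. Tensoring with $R/J$ gives
\[
\ell(R/J^q)\leq\ell(R/J^{[q]})\leq q^d\ell(R/J)+C_1q^d\,\ell\big(R/(\fm^N,\gamma)\big).
\]
Divide by $q^d$, let $q\to\infty$, and use $\dim(R/\gamma R)=d-1$.
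\end{proof}

The constant $C_R$ may depend on $p$. It will only occur in terms that vanish in a limit taken in a fixed ring.

\begin{proposition}\label{prop:approx}
Assume $(R,\Delta)$ is strongly $F$-regular. Let $J$ be an invariant $\fm$-primary ideal and $L\geq1$ an integer. There is an ideal $\fc$ with $\fm^{L^{d+1}}\subseteq\fc\subseteq\fm$ and the following properties.
\begin{enumerate}
\item\label{a:fpt} $\fpt(\fc)\leq(1+d/L)L^{-d}$.
\item\label{a:contain} $\gamma^qJ^n\subseteq\fc^q$ for some positive integers $n,q$ with $n/q\leq(1+1/L)L^d\fpt(J)$.
\item\label{a:vol} $\displaystyle\fpt(\fc)^d\mult(\fc)\leq\Big(1+\frac dL\Big)^d\bigg(\Big(1+\frac1L\Big)^d\fpt(J)^d\mult(J)+\frac{d\mult(R/\gamma R)}L\bigg)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $n=\lceil qL^d\fpt(J)\rceil$, with $q=p^e$ so large that the bound on $n/q$ in (\ref{a:contain}) holds. Theorem~\ref{thm:root}, applied to $J^n$, gives an ideal $\fc_0$ with
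\[
\gamma^qJ^n\subseteq\fc_0^{[q]}\subseteq J^n.
\]
Let $N=L^{d+1}$ and $\fc=\fc_0+\fm^N$. Then (\ref{a:contain}) holds.

The ideals $\fc_0^{[q]}$ and $\fc_0^q$ have the same integral closure. By Lemma~\ref{lem:basic},
\[
\fpt(\fc_0)\leq\frac qn\fpt(J)\leq L^{-d}\quad\text{and}\quad\fpt(\fm^N)\leq\frac dN.
\]
Adding these bounds proves (\ref{a:fpt}).

For $j\geq1$ we have $J^{nj}\subseteq(\fc^{qj}:\gamma^{qj})$. Therefore
\begin{align*}
\ell(R/\fc^{qj})&=\ell\big(R/(\fc^{qj}:\gamma^{qj})\big)+\ell\big(R/(\fc^{qj},\gamma^{qj})\big)\\
&\leq\ell(R/J^{nj})+qj\,\ell\big(R/(\fm^{Nqj},\gamma)\big).
\end{align*}
Multiply by $d!/(qj)^d$ and let $j\to\infty$. This gives
\[
\mult(\fc)\leq(n/q)^d\mult(J)+d\mult(R/\gamma R)L^{d^2-1}.
\]
Together with (\ref{a:fpt}) and the bound on $n/q$, this proves (\ref{a:vol}).
\end{proof}

\subsection{Invariant Ideals Compute the $F$-volume}
We minimize a quadratic energy on a set of filtrations that is closed under the averaging operation of \cite{XZ}. As in the Bruhat--Tits fixed point theorem, a near-minimizer is almost fixed by $G$. We work modulo a power of $\fm$, and there this forces most ideals of the filtration to be exactly invariant.

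\begin{theorem}\label{thm:symmetrize}
If $(R,\Delta)$ is strongly $F$-regular, then
\[
\Fvol(R,\Delta)=\inf\{\fpt(J)^d\mult(J)\mid J\text{ is invariant and $\fm$-primary}\}.
\]
\end{theorem}

\begin{proof}
Let $W$ be the infimum on the right. It is finite because $\fm$ is invariant. Fix an $\fm$-primary ideal $\fa$ and put $t=\fpt(\fa)$. We must show that $W\leq t^d\mult(\fa)$.

Choose $a$ with $\fm^a\subseteq\fa$. For a large integer $T$ put $N=a\lceil tT\rceil$. Ideals of $R$ containing a power of $\fm$ are identified with their extensions to $\widehat R$, so $G$ acts on them.

\smallskip
\emph{Step 1: admissible filtrations.}
In this proof a \emph{filtration} is a decreasing, left-continuous family of ideals $\cF=(\cF_\lambda)_{0\leq\lambda\leq T}$ with $\cF_0=R$ and $\cF_T\supseteq\fm^N$. There are a $k$-basis $(v_i)$ of $R/\fm^N$ and \emph{weights} $w_i\in[0,T]$ such that $\cF_\lambda/\fm^N$ is spanned by the $v_i$ with $w_i\geq\lambda$. The multiset of weights depends only on $\cF$. Define the \emph{energy}
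\begin{equation}\label{eq:energy}
\mathcal E(\cF)=\sum_i(T-w_i)^2=2\int_0^T(T-\lambda)\,\ell(R/\cF_\lambda)\,d\lambda.
\end{equation}
Call $\cF$ \emph{admissible} if, for all $e$ and $n$,
\[
\cF_{\lambda_1}\cdots\cF_{\lambda_n}\subseteq I_e\quad\text{whenever}\quad\lambda_1+\dots+\lambda_n>p^e.
\]
By Lemma~\ref{lem:basic}~(\ref{b:sup}), the filtration $\cA_\lambda=\fa^{\lceil t\lambda\rceil}$ is admissible. The ideals $I_e$ and $\fm^N$ are invariant, so $G$ preserves admissibility and energy.

Suppose $\cF$ is admissible and $\lambda>0$. Then $(\cF_\lambda)^n\subseteq I_e$ for $n>p^e/\lambda$. Hence $\cF_\lambda$ is a proper ideal and
\begin{equation}\label{eq:step}
\fpt(\cF_\lambda)\leq1/\lambda.
\end{equation}

\smallskip
\emph{Step 2: midpoints.}
For admissible filtrations $\cF$ and $\cG$, put
\[
\cH_\lambda=\sum_{\substack{u+u'=2\lambda\\0\leq u,u'\leq T}}\cF_u\cap\cG_{u'}.
\]
Two flags in a finite-dimensional vector space have a common adapted basis. Choose such a basis $(v_i)$ of $R/\fm^N$, with weights $w_i$ for $\cF$ and $w_i'$ for $\cG$. Then $\cH_\lambda/\fm^N$ is spanned by the $v_i$ with $w_i+w_i'\geq2\lambda$. So $\cH$ is a filtration with weights $(w_i+w_i')/2$, and
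\begin{equation}\label{eq:parallelogram}
\mathcal E(\cH)=\frac{\mathcal E(\cF)+\mathcal E(\cG)}2-\frac14\sum_i(w_i-w_i')^2.
\end{equation}

The filtration $\cH$ is admissible. Indeed, if $\sum_j\lambda_j>p^e$, then $\prod_j\cH_{\lambda_j}$ is a sum of products $\prod_j(\cF_{u_j}\cap\cG_{u_j'})$ with $\sum_ju_j+\sum_ju_j'>2p^e$. One of these two sums exceeds $p^e$, so each such product lies in $I_e$.

\smallskip
\emph{Step 3: a near-minimizer.}
Let $\mathcal E_0$ be the infimum of the energies of admissible filtrations, and let $\eta=1/(2\ell(R/\fm^N))$. Choose an admissible $\cF$ with
\[
\mathcal E(\cF)\leq\mathcal E(\cA)\quad\text{and}\quad\mathcal E(\cF)<\mathcal E_0+\eta^2/4.
\]
Let $S$ be the set of $\lambda\in(0,T]$ at distance at least $\eta$ from every weight of $\cF$. The complement of $S$ in $[0,T]$ has measure at most $1$.

Let $\sigma\in G$ and apply Step~2 with $\cG=\sigma(\cF)$. Since $\mathcal E(\cH)\geq\mathcal E_0$, equation \eqref{eq:parallelogram} gives $|w_i-w_i'|<\eta$ for all $i$. For $\lambda\in S$, the conditions $w_i\geq\lambda$ and $w_i'\geq\lambda$ are therefore equivalent, so $\sigma(\cF_\lambda)=\cF_\lambda$. The set $S$ does not depend on $\sigma$. Hence $\cF_\lambda$ is invariant for every $\lambda\in S$.

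\smallskip
\emph{Step 4: comparison of energies.}
For $\lambda\in S$, the definition of $W$ and \eqref{eq:step} give $\mult(\cF_\lambda)\geq W\lambda^d$. By Lemma~\ref{lem:lech},
\[
d!\,\ell(R/\cF_\lambda)\geq W\lambda^d-C_RN^{d-1}.
\]
We have $N=O(T)$ and $\int_0^T(T-\lambda)\lambda^d\,d\lambda=d!\,T^{d+2}/(d+2)!$. Integrating over $S$ in \eqref{eq:energy} gives
\[
\mathcal E(\cF)\geq\frac{2W}{(d+2)!}T^{d+2}-O(T^{d+1}).
\]
On the other hand, the Hilbert--Samuel polynomial of $\fa$ gives
\[
\mathcal E(\cA)=\frac{2t^d\mult(\fa)}{(d+2)!}T^{d+2}+O(T^{d+1}).
\]
The implied constants do not depend on $T$ or $\cF$. Since $\mathcal E(\cF)\leq\mathcal E(\cA)$, letting $T\to\infty$ yields $W\leq t^d\mult(\fa)$.
\end{proof}

\subsection{The $F$-signature}
Assume $(R,\Delta)$ is strongly $F$-regular, and put
\[
J_e=\delta I_e+\fm^{[q]}.
\]
This ideal is invariant and $\fm$-primary. By Lemma~\ref{lem:basic}~(\ref{b:skoda}) and (\ref{b:frob}),
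\begin{equation}\label{eq:Je}
\fpt(J_e)\leq d/q.
\end{equation}

The first assertion below is Liu's comparison, see \cite[Section~6]{LLX}. The second uses the duality that Pande exploited for cones over Fano varieties, \cite{Pande}. We include proofs in the generality needed here.

\begin{proposition}\label{prop:signature}
In Setting~\ref{set:p},
\[
d!\,s(R,\Delta)\leq\Fvol(R,\Delta)\leq d!\,d^d\,s(R,\Delta).
\]
If $K_R+\Delta$ is $\QQ$-Cartier, then $d!\,2^{d-1}s(R,\Delta)\leq\Fvol(R,\Delta)$.
\end{proposition}

\begin{proof}
We may assume that the pair is strongly $F$-regular, since otherwise all terms vanish. If $\fa$ is $\fm$-primary, then $\ell(R/I_e)\leq\ell(R/\fa^{\nu_e(\fa)+1})$. This gives the first inequality.

Since $I_e\subseteq(J_e:\delta)$, we have
\[
\ell(R/J_e)\leq\ell(R/I_e)+\ell\big(R/(\fm^{[q]},\delta)\big)=\ell(R/I_e)+O(q^{d-1}).
\]
The ideal $J_e$ contains a power of $\fm$ with exponent $O(q)$. By Lemma~\ref{lem:lech} and \eqref{eq:Je},
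\[
\Fvol(R,\Delta)\leq(d/q)^d\big(d!\,\ell(R/I_e)+O(q^{d-1})\big).
\]
Letting $e\to\infty$ gives the second inequality.

Suppose $K_R+\Delta$ is $\QQ$-Cartier. We have
\[
\Hom_R(F^e_*R(\lceil q\Delta\rceil),R)\cong F^e_*R\big((1-q)K_R-\lceil q\Delta\rceil\big),
\]
and the divisors on the right fall into finitely many classes. So there are an element $0\neq h\in\fm$, independent of $e$, and maps $\varphi_e$ such that $F^e_*h$ multiplies this module into the $F^e_*R$-span of $\varphi_e$. Put
\[
I_e'=\{r\in R\mid\varphi_e(F^e_*(rR))\subseteq\fm\}.
\]
Then $hI_e'\subseteq I_e\subseteq I_e'$. As above, $\ell(R/I_e)\leq\ell(R/I_e')+O(q^{d-1})$.

The rule $(F^e_*r,F^e_*r')\mapsto\varphi_e(F^e_*(rr'))\bmod\fm$ is a nondegenerate symmetric $k$-bilinear form on $F^e_*(R/I_e')$. Let $\fa$ be $\fm$-primary and $n=\lfloor\nu_e(\fa)/2\rfloor+1$. The form vanishes on the image of $F^e_*\fa^n$, so this subspace has at most half the total dimension. Thus $\ell(R/I_e')\leq2\ell(R/\fa^n)$. In the limit, $d!\,s(R,\Delta)\leq2^{1-d}\fpt(\fa)^d\mult(\fa)$.
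\end{proof}

\section{Uniform Comparison of Thresholds and Volumes}\label{sec:main}

\subsection{Klt Pairs}
The next theorem extends Lemma~\ref{lem:bounded} from ideals of bounded complexity to all invariant $\fm$-primary ideals.

\begin{theorem}\label{thm:uniform}
Let $(R,\Delta)$ be a complex klt singularity with Taylor multiplier $\delta$, and let $\epsilon>0$. For general $\mu$, every $\fm_\mu$-primary ideal $J\subseteq R_\mu$ that is invariant with respect to $\delta_\mu$ satisfies
\[
\fpt(J)\geq(1-\epsilon)\lct(J)\quad\text{and}\quad\fpt(J)^d\mult(J)\geq\nvol(R,\Delta)-\epsilon.
\]
\end{theorem}

\begin{proof}
Let $C=\max\{\mult(R/\gamma R),\,1/\lct(\gamma)\}$. For general $\mu$ these two numbers are unchanged by reduction, the pair $(R_\mu,\Delta_\mu)$ is strongly $F$-regular, and $\delta_\mu$ is a Taylor multiplier. Fix an integer $L\geq2$. We also require $\mu$ to satisfy Lemma~\ref{lem:bounded} for $N=L^{d+1}$ and error $1/L$. None of these conditions involves $J$.

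Given $J$, let $\fc$ be as in Proposition~\ref{prop:approx}. Then \eqref{eq:bounded} applies to $\fc$. Combining it with Proposition~\ref{prop:approx}~(\ref{a:vol}) gives
\begin{equation}\label{eq:finalvol}
\Big(\frac{1-1/L}{1+d/L}\Big)^d\nvol(R,\Delta)\leq\Big(1+\frac1L\Big)^d\fpt(J)^d\mult(J)+\frac{dC}L.
\end{equation}
Similarly, Proposition~\ref{prop:approx}~(\ref{a:fpt}) and (\ref{a:contain}), together with \eqref{eq:bounded} and \eqref{eq:lct}, give
\[
\frac{1-1/L}{1+d/L}\,L^d\leq\frac{1-1/L}{\fpt(\fc)}\leq\frac1{\lct(\fc)}\leq C+\Big(1+\frac1L\Big)L^d\,\frac{\fpt(J)}{\lct(J)}.
\]
Hence
\begin{equation}\label{eq:finalfpt}
\frac{1-1/L}{1+d/L}\leq\Big(1+\frac1L\Big)\frac{\fpt(J)}{\lct(J)}+\frac C{L^d}.
\end{equation}
If $L$ is large in terms of $d$, $C$, $\nvol(R,\Delta)$ and $\epsilon$, then \eqref{eq:finalvol} and \eqref{eq:finalfpt} imply the theorem.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:volume}~(1)]
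Theorems~\ref{thm:symmetrize} and~\ref{thm:uniform} give
\[
\liminf_\mu\Fvol(R_\mu,\Delta_\mu)\geq\nvol(R,\Delta).
\]
If $\fa\subseteq R$ is $\fm$-primary, then Theorem~\ref{thm:one} gives $\Fvol(R_\mu,\Delta_\mu)\leq\lct(\fa)^d\mult(\fa)$ for general $\mu$. Taking the infimum over $\fa$ bounds the upper limit by $\nvol(R,\Delta)$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:thresholds}]
Only the lower bound needs proof, and we may assume $\epsilon<1$. Let $\mu$ be as in Theorem~\ref{thm:uniform}, and let $\fa\subseteq R_\mu$ be a nonzero proper ideal. For large $e$ we have $\delta_\mu\fa^{\nu_e(\fa)+1}\subseteq J_e$. By \eqref{eq:Je}, Theorem~\ref{thm:uniform} and \eqref{eq:lct},
\[
\frac{(1-\epsilon)q}d\leq\frac{1-\epsilon}{\fpt(J_e)}\leq\frac1{\lct(J_e)}\leq\frac1{\lct(\delta_\mu)}+\frac{\nu_e(\fa)+1}{\lct(\fa)}.
\]
Divide by $q$ and let $e\to\infty$.
\end{proof}

\subsection{Arbitrary Normal Singularities}
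When no boundary is given, we construct one in characteristic zero from the splittings of the rings $R_\mu$. Theorem~\ref{thm:root} lets us bound its denominator independently of $p$.

\begin{proof}[Proof of Main Theorem~\ref{main:volume}~(2)]
Adding a boundary enlarges the splitting ideals, so $\Fvol(R_\mu)\geq\Fvol(R_\mu,\Delta_\mu)$. Part (1) gives $\liminf_\mu\Fvol(R_\mu)\geq\nvol(R)$.

Suppose $0<W<\limsup_\mu\Fvol(R_\mu)$. We must show that $\nvol(R)\geq W$. Let $\Sigma$ be the set of reductions with $\Fvol(R_\mu)>W$. For $\mu\in\Sigma$ the ring $R_\mu$ is strongly $F$-regular. Any condition that holds for general $\mu$ holds for some $\mu\in\Sigma$, also after enlarging the model. In this proof all $F$-pure thresholds are taken without boundary, and we often omit the subscript $\mu$.

Choose a rational top form $\omega$ whose divisor $K$ on $\Spec(R)$ is effective, and put $\fb_m=R(-mK)$. Choose a Taylor multiplier $\delta\in\fb_1$. For a prime divisor $E$ over $\Spec(R)$ and an integer $M\geq2$, define
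\[
a_M(E)=1+\ord_E(\omega)-\frac{\ord_E(\fb_M)}M.
\]

\smallskip
\emph{Step 1: there is $\rho>0$ with $\fpt(\gamma_\mu)\geq\rho$ for general $\mu\in\Sigma$.}
Let $C=\mult(R/\gamma R)$ and $\fa=(\gamma)+\fm^L\subseteq R_\mu$. Since $\ell(R_\mu/\fa^j)\leq j\,\ell(R_\mu/(\gamma,\fm^{Lj}))$, we have $\mult(\fa)\leq dCL^{d-1}$. By Lemma~\ref{lem:basic},
\[
W<\big(\fpt(\gamma_\mu)+d/L\big)^d\,dCL^{d-1}.
\]
Choose $L$ with $(2d)^ddC/L<W$. Then $\rho=d/L$ works.

\smallskip
\emph{Step 2: for fixed $E$, $M$ and $0\neq\fa\subseteq\fm$, and for general $\mu\in\Sigma$,}
\begin{equation}\label{eq:aM}
\fpt(\fa_\mu)\ord_E(\fa)\leq a_M(E)+\frac{\ord_E(\gamma)}M.
\end{equation}
The orders in \eqref{eq:aM} are preserved by general reduction. So we work in $R_\mu$, where $\fb_m$ denotes $R_\mu(-mK_\mu)$ for every $m$. The ideal $\fb_{Mq}$ is invariant. Any ideal $\fc$ with $\fc^{[q]}\subseteq\fb_{Mq}$ lies in $\fb_M$. Hence Theorem~\ref{thm:root} gives
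\[
\gamma^q\fb_{Mq}\subseteq\fb_M^{[q]}.
\]
If $u\in\fb_{q-1}$, then $(\delta u)^M\in\fb_{Mq}$. Therefore
\begin{equation}\label{eq:u}
\ord_E(u)\geq\frac qM\big(\ord_E(\fb_M)-\ord_E(\gamma)\big)-\ord_E(\delta).
\end{equation}

Under the isomorphism $\Hom_{R_\mu}(F^e_*R_\mu,R_\mu)\cong F^e_*\fb_{q-1}$, a nonzero element $u$ corresponds to a map with associated boundary $\frac1{q-1}\Div(u)-K$. If the map is surjective, this boundary defines an $F$-pure pair, which is log canonical by \cite[Theorem~3.3]{HW}. Choose $r\in\fa^{\nu_e(\fa)}\setminus I_e$. For some $u\in\fb_{q-1}$ the map corresponding to $ru$ is surjective, so
\[
\nu_e(\fa)\ord_E(\fa)+\ord_E(u)\leq\ord_E(ru)\leq(q-1)\big(1+\ord_E(\omega)\big).
\]
Insert \eqref{eq:u}, divide by $q$, and let $e\to\infty$. This proves \eqref{eq:aM}.

\smallskip
\emph{Step 3: the boundary.}
Fix $M\geq2$ with $M>1/\rho$. By Step~1 and \eqref{eq:aM} for $\fa=(\gamma)$, every $E$ satisfies
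\begin{equation}\label{eq:positive}
a_M(E)\geq(\rho-1/M)\ord_E(\gamma).
\end{equation}
If $\ord_E(\gamma)=0$, then the generic point of the center of $E$ is a smooth point outside $\Supp(K)$, and $a_M(E)$ is an ordinary log discrepancy. So $a_M(E)>0$ for all $E$.

Take a log resolution $Y\to\Spec(R)$ of $\fb_M$ and $\delta$. Write $\fb_M\mathcal O_Y=\mathcal O_Y(-D)$ and $K_Y=\Div_Y(\omega)$. Then $a_M$ is the log discrepancy function of $(Y,\frac1MD-K_Y)$. The divisor $\frac1MD-K_Y$ has simple normal crossing support and coefficients less than $1$.

Let $f$ be a general $\CC$-linear combination of generators of $\fb_M$, and write $\Div_Y(f)=D+H$. By Bertini's theorem, $(Y,\frac1MD-K_Y+H)$ has nonnegative log discrepancies. That is, $\ord_E(H)\leq a_M(E)$ for all $E$. The divisor $\Delta=\frac1M\Div(f)-K$ is effective, $K+\Delta$ is $\QQ$-Cartier, and
\[
A_\Delta(E)=a_M(E)-\frac{\ord_E(H)}M\geq\Big(1-\frac1M\Big)a_M(E)>0.
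\]
Thus $(R,\Delta)$ is klt.

Let $\fa\subseteq R$ be $\fm$-primary, and let $E$ compute its log canonical threshold with respect to $\Delta$. By \eqref{eq:aM} and \eqref{eq:positive}, for general $\mu\in\Sigma$,
\[
\lct(\fa)=\frac{A_\Delta(E)}{\ord_E(\fa)}\geq\Big(1-\frac1M\Big)\Big(1-\frac1{\rho M}\Big)\fpt(\fa_\mu).
\]
Also $\fpt(\fa_\mu)^d\mult(\fa)>W$ for general $\mu\in\Sigma$. Since $\fa$ was arbitrary,
\[
\nvol(R)\geq\nvol(R,\Delta)\geq\Big(1-\frac1M\Big)^d\Big(1-\frac1{\rho M}\Big)^dW.
\]
Let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{main:signature}]
Apply Proposition~\ref{prop:signature} to each general reduction and use Main Theorem~\ref{main:volume}.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $R$ be the local ring of $\CC^d$ at the origin, and let $f=x_1^{q+1}+\dots+x_d^{q+1}\in R_\mu$ with $q\geq d$. Since $f\in\fm^{[q]}$, we have $\fpt(f)\leq1/q$. Blowing up the origin is a log resolution, so $\lct(f)=d/(q+1)$. Thus the factor $d$ in Main Theorem~\ref{main:thresholds} cannot be lowered.

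For $d\geq2$, the anticanonical cone over $(\mathbb P^1)^{d-1}$ has normalized volume $2^{d-1}(d-1)!$. Its $F$-signature is $1/d$ by the toric formula of \cite{WY}. So the upper bound for klt pairs in Main Theorem~\ref{main:signature} is attained.
\end{remark}

\section{Symbolic Powers and Fano Varieties}\label{sec:applications}

\subsection{The Uniform Symbolic Topology Property}

\begin{corollary}\label{cor:ustp}
Let $R$ be a complex singularity of klt type and dimension $d$. Let $I$ be a nonzero proper ideal and $h$ the largest height of an associated prime of $I$. Then $I^{(Cn)}\subseteq I^n$ for all $n\in\NN$, where
\[
C=d\left\lceil\frac{d!\,d^d\,h}{\nvol(R)}\right\rceil.
\]
\end{corollary}

\begin{proof}
Put $s=\liminf_\mu s(R_\mu)$. Luo and Polstra prove that $I^{(d\lceil h/s\rceil n)}\subseteq I^n$ for all $n$, \cite[Main Theorem~4]{LuoPolstra}. Their reductions have finite residue fields, and passing to the algebraic closure does not change the $F$-signature. By Main Theorem~\ref{main:signature}, $1/s\leq d!\,d^d/\nvol(R)$.
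\end{proof}

\begin{remark}
The linear dependence on $1/\nvol(R)$ is optimal. For $d,m\geq2$, consider the hypersurface $xy=z^m$ in $\CC^{d+1}$, localized at the origin. It is a quotient singularity of normalized volume $d^d/m$, \cite{LiXu}. The prime $\fp=(x,z)$ has $\fp^{(mj)}=(x^j)\not\subseteq\fp^{j+1}$ for all $j$. So any valid constant $C$ is at least $m$.
\end{remark}

\subsection{K-semistability}
Let $V$ be a complex klt Fano variety of dimension $n\geq1$, and choose $r\geq1$ with $rK_V$ Cartier. Let $R$ be the local ring at the vertex of $\bigoplus_{j\geq0}H^0(V,-jrK_V)$, graded so that $H^0(V,-mK_V)$ has degree $m$. Then $R$ is klt of dimension $d=n+1$. By \cite{Li17,LiLiu,LiXu}, the variety $V$ is K-semistable if and only if $\nvol(R)=(-K_V)^n/r$.

The second part of the next corollary bounds Pande's Frobenius $\alpha$-invariant, \cite{Pande}. It is the counterpart of the inequality $\alpha(V)\geq1/(n+1)$ of Fujita and Odaka \cite{FO}, and it is sharp for projective space.

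\begin{corollary}\label{cor:fano}
With the notation above:
\begin{enumerate}
\item $V$ is K-semistable if and only if $\lim_\mu\Fvol(R_\mu)=(-K_V)^n/r$.
\item Suppose $V$ is K-semistable, and let $\epsilon>0$. For general $\mu$, every nonzero homogeneous $f\in R_\mu$ of positive degree satisfies
\[
\deg(f)\fpt(f)\geq\frac1{n+1}-\epsilon.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Main Theorem~\ref{main:volume}. For (2), fix an integer $a\geq2$. For general $\mu$ we have $\Fvol(R_\mu)\geq(1-a^{-2})(-K_V)^n/r$, the Hilbert function of the graded ring is unchanged, and the degree valuation has log discrepancy $1$. If $h\notin I_e$ is homogeneous of positive degree, then
\[
1/q\leq\fpt(h)\leq\lct(h)\leq1/\deg(h).
\]
So $I_e$ contains all homogeneous elements of degree greater than $q$.

Let $m=\deg(f)$, $t=\fpt(f)$ and $b=(a+1)m$. Replacing $f$ by a power does not change $mt$. We may therefore assume that there is a homogeneous system of parameters $f^a,g_1,\dots,g_n$ with $\deg(g_i)=b$. The ideal $\fa$ that it generates has
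\[
\mult(\fa)=am\,b^n(-K_V)^n/r.
\]
Suppose the product of $f^{ai}$ with $j$ factors from $g_1,\dots,g_n$ lies outside $I_e$. Then $ai\leq tq$ and $ami+bj\leq q$, so $b(i+j)\leq q(1+mt/a)$. Hence $\fpt(\fa)\leq(1+mt/a)/b$. Comparing $\fpt(\fa)^d\mult(\fa)$ with $\Fvol(R_\mu)$ gives
\[
1-\frac1{a^2}\leq\Big(1+\frac{mt}a\Big)^d\frac a{a+1}.
\]
Thus
\[
mt\geq a\Big(\big((1-a^{-2})(1+a^{-1})\big)^{1/d}-1\Big).
\]
The right side does not depend on $f$ and tends to $1/d$ as $a\to\infty$.
\end{proof}

\begin{thebibliography}{HMQS20}

\bibitem[AL03]{AL} I.~M. Aberbach and G.~J. Leuschke, \emph{The $F$-signature and strong $F$-regularity}, Math. Res. Lett. \textbf{10} (2003).

\bibitem[AA26]{AA} R.~Ajit and D.~Apsley, \emph{Uniform positivity of the $F$-signature and pure descent of klt singularities}, arXiv:2611.26163.

\bibitem[AM69]{AM} M.~F. Atiyah and I.~G. Macdonald, \emph{Introduction to commutative algebra}, Addison-Wesley, 1969.

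\bibitem[BST12]{BST} M.~Blickle, K.~Schwede, and K.~Tucker, \emph{$F$-signature of pairs and the asymptotic behavior of Frobenius splittings}, Adv. Math. \textbf{231} (2012).

\bibitem[BL21]{BlumLiu} H.~Blum and Y.~Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[BLQ24]{BLQ} H.~Blum, Y.~Liu, and L.~Qi, \emph{Convexity of multiplicities of filtrations on local rings}, Compos. Math. \textbf{160} (2024).

\bibitem[CST18]{CST} J.~Carvajal-Rojas, K.~Schwede, and K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[FO18]{FO} K.~Fujita and Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

\bibitem[HW02]{HW} N.~Hara and K.-i. Watanabe, \emph{F-regular and F-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002).

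\bibitem[HY03]{HY} N.~Hara and K.-i. Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. \textbf{355} (2003).

\bibitem[HMQS20]{HMQS} C.~Huneke, L.~Ma, P.~H. Quy, and I.~Smirnov, \emph{Asymptotic Lech's inequality}, Adv. Math. \textbf{372} (2020).

\bibitem[Li17]{Li17} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017).

\bibitem[Li18]{Li18} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018).

\bibitem[LL19]{LiLiu} C.~Li and Y.~Liu, \emph{K\"ahler--Einstein metrics and volume minimization}, Adv. Math. \textbf{341} (2019).

\bibitem[LLX20]{LLX} C.~Li, Y.~Liu, and C.~Xu, \emph{A guided tour to normalized volume}, Geometric analysis, Progr. Math. \textbf{333}, Birkh\"auser, 2020.

\bibitem[LX20]{LiXu} C.~Li and C.~Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. \textbf{22} (2020).

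\bibitem[Liu18]{Liu} Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. \textbf{154} (2018).

\bibitem[LiuP26]{LiuPande} Y.~Liu and S.~Pande, \emph{On positivity of the limit $F$-signature}, arXiv:2605.16636.

\bibitem[LuoP26]{LuoPolstra} H.~Luo and T.~Polstra, \emph{Uniform positivity of $F$-signature and effective ideal containments}, arXiv:2611.25974.

\bibitem[MTW05]{MTW} M.~Musta\c{t}\u{a}, S.~Takagi, and K.-i. Watanabe, \emph{F-thresholds and Bernstein--Sato polynomials}, European Congress of Mathematics, Eur. Math. Soc., 2005.

\bibitem[Pan23]{Pande} S.~Pande, \emph{A Frobenius version of Tian's alpha-invariant}, preprint, 2023.

\bibitem[Pol24]{Polstra} T.~Polstra, \emph{Strong $F$-regularity and the Uniform Symbolic Topology Property}, arXiv:2411.01480.

\bibitem[Tak04]{Takagi} S.~Takagi, \emph{An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. \textbf{13} (2004).

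\bibitem[TW04]{TW} S.~Takagi and K.-i. Watanabe, \emph{On F-pure thresholds}, J. Algebra \textbf{282} (2004).

\bibitem[TY]{TY} S.~Takagi and T.~Yamaguchi, \emph{Uniform positivity of $F$-signature under reduction modulo $p$}, preprint.

\bibitem[Tuc12]{Tucker} K.~Tucker, \emph{$F$-signature exists}, Invent. Math. \textbf{190} (2012).

\bibitem[WY04]{WY} K.-i. Watanabe and K.-i. Yoshida, \emph{Minimal relative Hilbert--Kunz multiplicity}, Illinois J. Math. \textbf{48} (2004).

\bibitem[XZ21]{XZ} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\end{thebibliography}

\end{document}
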